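\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[Structure theory of entropy dissipation measures]{Structure theory of entropy dissipation measures for scalar conservation laws in two and three space dimensions}
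\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the entropy dissipation of a bounded entropy solution of a scalar conservation law in two or three space dimensions is concentrated on the shock set. The result holds for every smooth flux satisfying the nondegeneracy condition of Lions, Perthame and Tadmor, and requires no bound on the total variation. This answers, for these dimensions and fluxes, a question left open by De~Lellis, Otto and Westdickenberg. The proof localizes the dissipation measure in charts in which the equation is close to the multidimensional Burgers equation. An estimate obtained by doubling the variables then shows that, in most charts, an approximate shock persists at all smaller scales.

As a consequence, we obtain Vol'pert's formula for the production of every entropy. We also show that in high dimensions an arbitrarily small measure source allows shocks to split indefinitely, so that entropy is dissipated on a set of continuity points.
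\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Entropy solutions of a scalar conservation law
\begin{equation}\label{eq:cl}
 \partial_t u+\Div_x F(u)=0,\qquad x\in\R^d,
\end{equation}
dissipate entropy, and one expects this to happen only on shocks. For solutions of bounded variation, this follows from Vol'pert's chain rule \cite{Vo}. A solution with merely bounded data need not have locally bounded variation, even if the flux is genuinely nonlinear. De~Lellis, Otto and Westdickenberg \cite{DOW} proved that it nevertheless has a rectifiable shock set $J$ with one-sided traces. They left open whether the dissipation is concentrated on $J$; see also \cite{COW,Si}. This is the counterpart of De~Giorgi's theorem that the perimeter measure of a set is carried by its reduced boundary. The alternative is that a cascade of ever weaker fronts dissipates a positive amount of entropy at points where the solution is continuous.

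\medskip
Earlier work falls into two groups. In \textit{one space dimension}, concentration was proved by De~Lellis and Rivi\`ere \cite{DR} under an assumption on the inflection points of the flux, and by Bianchini and Marconi \cite{BM} for all smooth fluxes. Marconi \cite{Ma2} extended it to weak solutions of the Burgers equation with finite entropy production. These proofs rely on features of the line, such as the ordering of characteristics. In \textit{several space dimensions}, the closest result is due to Silvestre \cite{Si}: the solution is continuous at every point outside $J$, and the dissipation vanishes outside the \textit{closure} of $J$. Since $J$ may be dense, this does not decide the question. Lagrangian representations and further fine properties are developed in \cite{Ma1}. We are not aware of a proof of concentration for general bounded entropy solutions with any genuinely nonlinear flux when $d\ge2$.

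\medskip
In this paper we prove concentration for $d=2$ and $d=3$ and all smooth fluxes that are nondegenerate in the sense of \cite{LPT} (Theorem~\ref{thm:main}). This covers the Burgers equation
\[
 \partial_tu+\partial_{x_1}\tfrac{u^2}{2}+\dots+\partial_{x_d}\tfrac{u^{d+1}}{d+1}=0
\]
and every real analytic flux whose graph does not lie in an affine hyperplane. The question remains open for $d\ge4$, and for fluxes that are genuinely nonlinear only in the qualitative sense of \cite{DOW}.

Our strategy resembles the localization scheme by which Koltai and V\"olkner \cite{KV} prove De~Giorgi's theorem on Riemannian manifolds without curvature bounds. They define the relevant measure intrinsically, transport it to charts in which a flat model applies, and return to pointwise statements through the covering properties of the images of balls. In our setting the model is the Burgers equation, and the chart at a point is determined by the value of the solution there. The charts degenerate as their size tends to zero. The bi-Lipschitz invariance used in \cite{KV} is therefore unavailable, and we prove the required transformation and covering lemmas directly.

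\medskip
Section~\ref{sec:prelim} fixes the notation and states the results we quote. The remaining sections proceed as follows.

\medskip
\textit{Adapted charts and solutions with small dissipation.} Section~\ref{sec:charts} introduces the charts, which are modeled on the anisotropic scaling used in \cite{Si,SS}. Lemma~\ref{lem:small} shows that if the dissipation in a chart is small, then the oscillation improves and one may pass to a smaller chart. An iteration of a related kind was used for the one-dimensional Burgers equation by Lamy and Otto \cite{LO}.

\medskip
\textit{The interaction functional and persistence of shocks.} In Section~\ref{sec:interaction} we keep the nonnegative term that is usually discarded in Kruzhkov's doubling of variables \cite{Kr}; its kinetic form appears in \cite{Pe}. The resulting estimate says that a solution rarely takes values near the levels at which it dissipates. On an interval of omitted values, the dissipation is approximately a polynomial in the level. Following the zeros of these polynomials through the scales, we show in Proposition~\ref{prop:persist} that the interval does not collapse. This is the main new step and the only place where the dimension is restricted.

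\medskip
\textit{Structure theory for the dissipation measure.} Section~\ref{sec:structure} combines the two preceding sections with a covering argument. We obtain Theorem~\ref{thm:main} and the formula for the entropy production in Corollary~\ref{cor:chain}.

\medskip
\textit{Splitting of shocks in high dimensions.} Section~\ref{sec:split} shows that the interval can collapse when $d$ is large, if one allows an arbitrarily small measure as a source in \eqref{eq:cl}. This is not a counterexample for entropy solutions. It does show that finiteness of the entropy production alone does not imply the chain rule.

\section{Preliminaries}\label{sec:prelim}

We treat time as one of $n=d+1\ge2$ independent variables. Let $\Omega\subset\R^n$ be open, let $A\in C^\infty(\R;\R^n)$ and put $a=A'$. Equation \eqref{eq:cl} corresponds to $A(v)=(v,F(v))$. Open balls are denoted by $B(x,r)$, and $B_r=B(0,r)$. We write $|S|$ for the Lebesgue measure of $S$.

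\begin{definition}
A function $u\in L^\infty(\Omega)$ is an \emph{entropy solution} for the flux $A$ if $\Div A(u)=0$ and, for every $v\in\R$, the distribution $m_v=m^u_v$ given by
\begin{equation}\label{eq:mv}
 \int\phi\,dm_v=\int_{\{u>v\}}\big(A(u)-A(v)\big)\cdot\nabla\phi\,dx,\qquad\phi\in C_c^\infty(\Omega),
\end{equation}
is a nonnegative measure. Its \emph{dissipation measure} and \emph{shock set} are
\[
 \mu=\mu^u:=\int_\R m_v\,dv,\qquad
 J=J^u:=\Big\{x\in\Omega:\ \limsup_{r\downarrow0}r^{1-n}\mu(B(x,r))>0\Big\}.
\]
\end{definition}

If $\eta\in C^2(\R)$ and $q'=\eta'a$, then
\begin{equation}\label{eq:entropy}
 -\Div q(u)=\int_\R\eta''(v)\,m_v\,dv.
\end{equation}
Thus $\mu$ is the dissipation of the entropy $u^2/2$, and it controls that of every other entropy.

\begin{remark}\label{rem:basic}
The following facts are immediate from \eqref{eq:mv}. The constants depend only on $n$, $\|u\|_\infty$ and a bound for $a$ on the range of $u$.
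\begin{enumerate}
\item The measure $m_v$ vanishes on every open set on which $u\le v$ a.e.\ or $u\ge v$ a.e.
\item If $B(x,2r)\subset\Omega$, then $m_v(B(x,r))+\mu(B(x,r))\le Cr^{n-1}$.
\item The function $v\mapsto\int\phi\,dm_v$ is Lipschitz with constant $C\|\nabla\phi\|_1$. Its right derivative is $-a(v)\cdot\int_{\{u>v\}}\nabla\phi\,dx$.
\end{enumerate}
\end{remark}

\begin{assumption}\label{ass}
For every $v\in\R$, the vectors $a^{(j)}(v)$, $j\ge0$, span $\R^n$.
\end{assumption}

By the standard sublevel set estimate, Assumption~\ref{ass} holds if and only if every compact interval $I$ admits $\alpha,C_A>0$ such that
\begin{equation}\label{eq:LPT}
 |\{v\in I:|a(v)\cdot\xi|<t\}|\le C_At^\alpha\qquad\text{for all }t>0,\ |\xi|=1.
\end{equation}
This is the condition of \cite{LPT}.

\begin{remark}\label{rem:wronskian}
We call $v$ \emph{nondegenerate} if $a(v),a'(v),\dots,a^{(n-1)}(v)$ are linearly independent. Under Assumption~\ref{ass}, a compact interval contains only finitely many degenerate values. Indeed, at a given $v_0$ the space of functions $\xi\cdot a$ has a basis with distinct finite vanishing orders $k_1,\dots,k_n$. The Wronskian of this basis is $(c+o(1))(v-v_0)^{\sum k_i-n(n-1)/2}$, where $c\ne0$ by Vandermonde's formula.
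\end{remark}

We use two groups of known results. The first consists of the velocity averaging estimate of \cite{LPT} and the local bound of \cite{Si}, the latter applied to $(u-k)_+$ and $(k-u)_+$.

\begin{theorem}[Lions--Perthame--Tadmor, Silvestre]\label{thm:estimates}
Let $u$ be an entropy solution with values in the interior of a compact interval $I$ on which \eqref{eq:LPT} holds. There are $\gamma\in(0,1)$ and $C>0$, depending only on $n,I,\alpha,C_A$ and $\|a\|_{C^1(I)}$, such that whenever $B(x,3r)\subset\Omega$,
\begin{enumerate}
\item $\fint_{B(x,r)}|u(y+z)-u(y)|\,dy\le C(|z|/r)^\gamma$ for $|z|\le r$;
\item $\|u-k\|_{L^\infty(B(x,r))}\le C\big(\fint_{B(x,2r)}|u-k|\,dy\big)^\gamma$ for $k\in I$.
\end{enumerate}
\end{theorem}

The second describes the shock set \cite{DOW} and its complement \cite{Si}.

\begin{theorem}[De~Lellis--Otto--Westdickenberg, Silvestre]\label{thm:known}
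Let Assumption~\ref{ass} hold and let $u$ be an entropy solution.
\begin{enumerate}
\item The set $J$ is countably $\calH^{n-1}$-rectifiable. At $\calH^{n-1}$-a.e.\ $x\in J$, with unit normal $\nu(x)$, the functions $u(x+ry)$ converge in $L^1_{\rm loc}$ as $r\downarrow0$ to constants $u^\pm(x)$ on the half spaces $\{\pm y\cdot\nu(x)>0\}$.
\item At every $x\in\Omega\setminus J$ the solution is continuous: there is a number $u(x)$ such that $\|u-u(x)\|_{L^\infty(B(x,r))}\to0$ as $r\downarrow0$.
\end{enumerate}
\end{theorem}

\section{Adapted charts and solutions with small dissipation}\label{sec:charts}

The model flux, its derivative and the associated dilations are
\[
 f_0(w)=\Big(w,\frac{w^2}2,\dots,\frac{w^n}n\Big),\qquad b=f_0',\qquad D_h=\operatorname{diag}(1,h,\dots,h^{n-1}).
\]

\begin{definition}
A \emph{$\delta$-normalized solution} is an entropy solution $U$ in $B_4$ with $|U|\le1$, for a smooth flux $f$ with $\|f-f_0\|_{C^n([-2,2])}\le\delta$.
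\end{definition}

We always take $\delta$ below a small dimensional threshold. Then $f'$ satisfies \eqref{eq:LPT} on $[-2,2]$ with $\alpha=1/(n-1)$ and a dimensional constant. Hence Remark~\ref{rem:basic} and Theorem~\ref{thm:estimates} apply to all normalized solutions with the same constants.

\subsection{Dependence of the dissipation on the chart}

For a nondegenerate value $v$ and $h>0$, let $M(v,h)$ be the matrix with columns $h^ja^{(j)}(v)/j!$, $j=0,\dots,n-1$. Note that $M(v,\lambda h)=M(v,h)D_\lambda$.

\begin{lemma}\label{lem:chart}
Let $V$ be a compact set of nondegenerate values. There is $C_V\ge1$ such that the following holds for $v\in V$, $0<h\le1/C_V$ and $M=M(v,h)$.
\begin{enumerate}
\item The flux $f(w)=h^{-1}M^{-1}(A(v+hw)-A(v))$ satisfies $\|f-f_0\|_{C^n([-2,2])}\le C_Vh$.
\item If $|v'-v|\le2h$ and $h'\le h$, then $\|M^{-1}M(v',h')\|\le C_0$, where $C_0\ge1$ depends only on $n$.
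\item Let $u$ be an entropy solution, and let $\Phi(y)=x+\ell My$ map $B_4$ into $\Omega$. Then $U=(u\circ\Phi-v)/h$ is an entropy solution for $f$. With $W=h^2\ell^{n-1}|\det M|$, one has on $\Phi(B_4)$
\begin{equation}\label{eq:push}
 \Phi_*m^U_w=\frac hW\,m^u_{v+hw},\qquad\Phi_*\mu^U=\frac1W\,\mu^u,\qquad\Phi(J^U)=J^u\cap\Phi(B_4).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Taylor's formula gives $a(v+hw)=Mb(w)+O(h^n)$ in $C^{n-1}([-2,2])$, and $\|M^{-1}\|\le Ch^{1-n}$ uniformly on $V$.

(ii) With $w=(v'-v)/h$, the columns of $M^{-1}M(v',h')$ are $(h'/h)^jf^{(j+1)}(w)/j!$. They are bounded by (i).

(iii) Insert $\phi\circ\Phi$ in \eqref{eq:mv} for $U$ and change variables, using $\nabla(\phi\circ\Phi)=\ell M^T(\nabla\phi)\circ\Phi$. This gives the first identity. Integration in $w$ gives the second, and the third follows because $\Phi$ is an invertible affine map.
\end{proof}

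\subsection{Improvement of the oscillation}

The first step of the next proof uses transport along several characteristic directions, as in the Liouville theorem of \cite{DOW}.

\begin{lemma}\label{lem:small}
\begin{enumerate}
\item For every $\kappa>0$ there is $\eps>0$ such that every $\eps$-normalized solution with $\mu(B_1)\le\eps$ has essential oscillation less than $\kappa$ on $B_\eps$.
\item For every sufficiently small $\lambda>0$ there is $\eps_0>0$ with the following property. If $U$ is $\eps_0$-normalized, $\mu(B_1)\le\eps_0$, and $U$ is continuous at the origin with $U(0)=0$, then $|U|\le\lambda$ a.e.\ on $\lambda D_\lambda B_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1) Let $U$ be an entropy solution in $B_1$ for $f_0$ with $|U|\le1$ and $\mu=0$. Then $U$ is continuous on $B_{1/2}$. If $U(0)=0$, then $|U|\le\tau$ on $cD_\tau B_1$ for all $\tau\in(0,1)$, where $c=c(n)>0$.}

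\textit{Proof of Step 1).} By Remark~\ref{rem:basic}(iii), we have $m_w=0$ and $b(w)\cdot\nabla\one_{\{U>w\}}=0$ for every $w$. Let $|w|\le2$ and put $w_i=w-i\tau/n$ for $i=1,\dots,n$. Let $z=\sum_it_ib(w_i)$ with $\sum_i|t_ib(w_i)|<1/2$. Moving successively in the directions $b(w_1),\dots,b(w_n)$, we find that for a.e.\ $y\in B_{1/2}$,
\begin{equation}\label{eq:chain}
 U(y)>w\quad\Longrightarrow\quad U(y+z)>w-\tau.
\end{equation}
Let $N_w$ be the unipotent matrix with $b(w+t)=N_wb(t)$. Then $b(w_i)=N_wD_\tau b(-i/n)$, and the vectors $b(-i/n)$ form a basis. Thus \eqref{eq:chain} holds for every $z\in cN_wD_\tau B_1$. Increasing the levels instead gives the corresponding upper bound. The set $cN_wD_\tau B_1$ contains a ball of radius $c'\tau^{n-1}$ about the origin, so $U$ is H\"older continuous on $B_{1/2}$. The last assertion follows by letting $y\to0$ and then $w\to0$.

\smallskip
\textit{Step 2) If $U_j$ is $1/j$-normalized and $\mu^{U_j}(B_1)\le1/j$, then a subsequence converges in $L^\infty(B_{1/4})$ to a solution as in Step 1.}

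\textit{Proof of Step 2).} By Theorem~\ref{thm:estimates}(i), a subsequence converges in $L^1(B_1)$ to some $U$. Passing to the limit in \eqref{eq:mv} shows that $U$ is as in Step 1. For $y\in B_{1/4}$ and small $r$, Theorem~\ref{thm:estimates}(ii) gives
\[
 \limsup_j\|U_j-U(y)\|_{L^\infty(B(y,r))}\le C\big(\operatorname{osc}_{B(y,2r)}U\big)^\gamma.
\]
Cover $B_{1/4}$ by finitely many such balls and let $r\downarrow0$.

\smallskip
Both assertions now follow by contradiction. For (ii), take $4\lambda\le2^{1-n}c$ and $\lambda\le1/16$. Then $\lambda D_\lambda B_4\subset cD_{\lambda/2}B_1\cap B_{1/4}$, and on this set the limit satisfies $|U|\le\lambda/2$.
\end{proof}

\begin{corollary}\label{cor:nondeg}
For every $\kappa>0$ there is $\theta=\theta(\kappa)>0$ with the following property. Let $U$ be $\theta$-normalized, $x\in B_1\cap\spt m_v$ and $r\le1/2$. Then
\[
 |\{|U-v|<\kappa\}\cap B(x,r)|\le\theta r^n\quad\Longrightarrow\quad\mu(B(x,r))\ge\theta r^{n-1}.
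\]
\end{corollary}

\begin{proof}
Take $\eps<1$ as in Lemma~\ref{lem:small}(i) and $\theta<\min\{\eps,|B_\eps|\}$. If the conclusion fails, we apply the lemma to $U(x+r\,\cdot)$ and find that $U$ oscillates by less than $\kappa$ on $B(x,\eps r)$. By Remark~\ref{rem:basic}(i), $v$ lies between the essential infimum and supremum of $U$ on this ball. Hence $|U-v|<\kappa$ a.e.\ there, contrary to the hypothesis.
\end{proof}

\section{The interaction functional and persistence of shocks}\label{sec:interaction}

\subsection{Doubling of variables}

\begin{lemma}\label{lem:doubling}
Let Assumption~\ref{ass} hold, let $u$ be an entropy solution with exponent $\gamma$ as in Theorem~\ref{thm:estimates}, and let $\Omega'\subset\subset\Omega$. There are $\rho,C>0$ such that
\[
 \int_{\Omega'}\int\varphi(x-y)\,dm_{u(y)}(x)\,dy\le C\int\varphi(z)|z|^\gamma\,dz
\]
for every lower semicontinuous $\varphi:\R^n\to[0,\infty]$ vanishing outside $B_\rho$.
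\end{lemma}

\begin{proof}
By monotone convergence we may assume $\varphi\in C_c^\infty(B_\rho)$. Fix $0\le\psi\in C_c^\infty(\Omega)$ with $\psi=1$ on $\Omega'$, take $\rho$ small, and set
\[
 Z(x,y)=\operatorname{sgn}(u(x)-u(y))\big(A(u(x))-A(u(y))\big),\qquad\Psi(x,y)=\psi(y)\varphi(x-y).
\]
Since $\Div A(u)=0$, we have $-\Div_xZ=2m_{u(y)}$ for fixed $y$. Likewise $-\Div_yZ=2m_{u(x)}\ge0$ for fixed $x$. Therefore
\[
 2\iint\Psi\,dm_{u(y)}(x)\,dy\le\iint Z\cdot(\nabla_x+\nabla_y)\Psi\,dx\,dy=\iint Z\cdot\nabla\psi(y)\,\varphi(x-y)\,dx\,dy.
\]
Now use $|Z|\le C|u(x)-u(y)|$ and Theorem~\ref{thm:estimates}(i).
\end{proof}

The lemma allows kernels $\varphi$ that are not integrable at the origin. This motivates the following definition.

\begin{definition}
For fixed $\beta\in(0,1)$, the \emph{interaction functional} of a normalized solution is
\[
 \calK(U):=\int_{B_2}\int_{B_2}|y'-y|^{-n-\beta}\,dm_{U(y)}(y')\,dy.
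\]
\end{definition}

\subsection{Dissipation profiles}

Let $U$ be a normalized solution with flux $f$. We consider the half-open dyadic cubes $G$ that meet $B_1$ and have side length $r_k=2^{-k-4}$ for some $k\ge0$, called the \emph{generation} of $G$. In the rest of this section $n\le4$, so that the concentric enlargement $5G$ lies in $B_2$. Fix smooth cutoffs with $\one_{3G}\le\phi_G\le\one_{5G}$ and $|\nabla\phi_G|\le C/r_k$. The \emph{profile} of $G$ is
\[
 F_G(w):=r_k^{1-n}\int\phi_G\,dm_w.
\]
By Remark~\ref{rem:basic}, it is nonnegative, vanishes at $\pm1$, and is Lipschitz with a dimensional constant $C_1$. If $G'$ is a child of $G$, then
\begin{equation}\label{eq:child}
 5G'\subset3G\qquad\text{and}\qquad F_{G'}\le2^{n-1}F_G.
\end{equation}
Let $\calP$ be the space of functions $p(w)=\xi_0+\xi\cdot f(w)$, with norm $\|p\|=|\xi_0|+|\xi|$.

\begin{lemma}\label{lem:profile}
Let $G$ be of generation $k$ and let $I\subset(-1,1)$ be an open interval with $|\{U\in I\}\cap5G|\le\tau r_k^n$. Then there is $p\in\calP$ with $\|p\|\le C$ and $|F_G-p|\le C\tau$ on $\overline I$.
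\end{lemma}

\begin{proof}
Take $p(w)=r_k^{1-n}\int_{\{U\ge\sup I\}}(f(U)-f(w))\cdot\nabla\phi_G\,dy$. By \eqref{eq:mv}, for $w\in\overline I$ the difference $F_G(w)-p(w)$ is the same integral over $\{w<U<\sup I\}$.
\end{proof}

\begin{lemma}\label{lem:interp}
Let $n\le4$. For all $p\in\calP$ and all distinct $w_1,\dots,w_5\in[-1,1]$,
\[
 \|p\|\le C\sum_{i=1}^5|p(w_i)|\prod_{l\ne i}|w_i-w_l|^{-1}.
\]
\end{lemma}

\begin{proof}
The function $p_0=\xi_0+\xi\cdot f_0$ is a polynomial of degree at most $n$. Newton's interpolation formula bounds its coefficients by divided differences:
\[
 \|p\|\le C\max_{0\le j\le n}\big|p_0[w_1,\dots,w_{j+1}]\big|,
\]
with $C$ independent of the nodes. The corresponding divided differences of $p-p_0$ are at most $\delta\|p\|$ in absolute value. For small $\delta$ we may therefore replace $p_0$ by $p$. Finally,
\[
 p[w_1,\dots,w_{j+1}]=\sum_{i\le j+1}p(w_i)\prod_{l\le j+1,\,l\ne i}(w_i-w_l)^{-1},
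\]
and all distances between the nodes are at most $2$.
\end{proof}

\subsection{Persistence of shocks}

\begin{proposition}\label{prop:persist}
Let $n\le4$ and $\beta\in(0,1)$. For every $\eps>0$ there is $\delta>0$ such that every $\delta$-normalized solution with $\calK(U)\le\delta$ satisfies
\[
 m_v(B_1\setminus J)\le\eps\qquad\text{for all }v\in[-1,1].
\]
\end{proposition}

We follow the interval around $v$ on which the profile is positive. Each endpoint is an approximate zero of a function in $\calP$. If an endpoint moves inward appreciably, it becomes an approximate double zero. A second substantial move would then produce five approximate zeros, which Lemma~\ref{lem:interp} excludes.

\begin{proof}
Fix $v$. Step 2 below determines a small $c_0$ and a large $\Lambda$ in terms of $n$ and $\eps$. With $\theta$ from Corollary~\ref{cor:nondeg}, put
\[
 \kappa_0=\frac{c_0}{4C_1},\qquad c_1=\frac{\theta(\kappa_0)}\Lambda,\qquad\kappa_1=\min\Big\{\kappa_0,\frac{c_1}{4C_1}\Big\},\qquad c_*=\min\Big\{c_0,c_1,\frac{\theta(\kappa_1)}\Lambda\Big\}.
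\]
We then choose $s>0$ small, and finally $\delta$ small in terms of $s$ and the preceding constants. Unless stated otherwise, $C$ may depend on $n,\beta,\eps$, but not on $s$ or $\delta$. Set
\[
 s_k=2^{-k\beta/4}s,\qquad L=(1-2^{-\beta/4})^{-1},\qquad\text{so that}\quad\sum_{j\ge k}s_j=Ls_k.
\]

Let $G$ be of generation $k$. If $F_G(v)\ge c_*$, let $I_G$ be the component of $\{F_G>s_k^2\}$ containing $v$. For small $s$,
\begin{equation}\label{eq:dist}
 \dist(v,\partial I_G)\ge\frac{F_G(v)}{2C_1}>2Ls.
\end{equation}
We call $G$ \emph{regular} if $\int_{5G}F_G(U(y))\,dy\le s_k^4r_k^n$. If $G$ is regular and $F_G(v)\ge c_*$, Chebyshev's inequality gives
\begin{equation}\label{eq:gap}
 |\{U\in I_G\}\cap5G|\le s_k^2r_k^n.
\end{equation}
Let $G'$ be a child of such a cube with $F_{G'}(v)\ge c_*$. An endpoint $e$ of $I_{G'}$ is \emph{inner} if $[e-s_k,e+s_k]\subset\overline{I_G}$. If there is an inner endpoint, we call $G'$ a \emph{cut}.

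\smallskip
\textit{Step 1) If $G'$ is a cut of generation $k+1$ with parent $G$, then there is $p\in\calP$ such that, for every inner endpoint $e$,}
\begin{equation}\label{eq:double}
 |F_{G'}-p|\le Cs_k^2\ \text{ on }\overline{I_G},\qquad|p(w)|\le C\big(s_k^2+|w-e|^2\big)\ \text{ on }[-1,1].
\end{equation}

\textit{Proof of Step 1).} The first bound follows from \eqref{eq:gap} and Lemma~\ref{lem:profile}. It implies $|p(e)|\le Cs_k^2$ and $p(e\pm s_k)\ge-Cs_k^2$. Since $|p''|\le C$, Taylor's formula gives $|p'(e)|\le Cs_k$, and then the second bound.

\smallskip
For each cut $G'$ of generation $k+1$, we select one inner endpoint $e$. We \emph{mark} the two levels $t_1,t_2$ between $e$ and $v$ at distances $Ls_k$ and $2Ls_k$ from $e$. They lie in $I_G$, so \eqref{eq:double} gives $F_{G'}(t_1)+F_{G'}(t_2)\le Cs_k^2$. Define
\[
 \sigma:=\sum_{k\ge0}\ \sum_{G'\text{ cut of generation }k+1}s_k^{-3/2}\,(m_{t_1}+m_{t_2})\llcorner3G'.
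\]
The cubes $5G'$ of one generation have bounded overlap, and $m_v(B_2)\le C$. Hence at most $Cr_k^{1-n}$ cubes of generation $k+1$ satisfy $F_{G'}(v)\ge c_*$. It follows that
\begin{equation}\label{eq:sigma}
 \sigma(\R^n)\le C\sum_ks_k^{1/2}\le Cs^{1/2}.
\end{equation}
For $x\in B_1$, let $G_k$ be the cube of generation $k$ containing $x$, and write $F_k=F_{G_k}$.

\smallskip
\textit{Step 2) Outside a set of $m_v$-measure at most $\eps$, every $x\in B_1$ lies in $\spt m_v$ and has the following properties:}
\begin{enumerate}[label=(\alph*)]
\item $F_0(v)\ge c_0$;
\item $\mu(B(x,r))\le\Lambda\,m_v(B(x,r))$ for all $r\le1$;
\item every $G_k$ is regular;
\item $\sigma(5G_k)\le r_k^{n-1}$ for every $k$.
\end{enumerate}

\textit{Proof of Step 2).} The number of cubes of generation zero is bounded, so (a) fails on a set of $m_v$-measure at most $C(n)c_0$. By the Besicovitch covering theorem, (b) fails on a set of $m_v$-measure at most $C(n)\mu(B_2)/\Lambda$. We fix $c_0$ and $\Lambda$ so that both bounds are at most $\eps/4$.

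If $G$ has generation $k$ and is not regular, then
\[
 r_k^{n-1}\le s^{-4}r_k^{-n-\beta}\int_{5G}m_{U(y)}(5G)\,dy.
\]
Summing over all cubes of all generations, we have
\[
 \sum_k\sum_Gr_k^{-n-\beta}\one_{5G}(y)\one_{5G}(y')\le C|y-y'|^{-n-\beta}.
\]
Since $m_v(G)\le Cr_k^{n-1}$, property (c) fails on a set of $m_v$-measure at most $Cs^{-4}\calK(U)\le Cs^{-4}\delta$.

Finally, the $5r$-covering lemma, Remark~\ref{rem:basic}(ii) and \eqref{eq:sigma} show that (d) fails on a set of $m_v$-measure at most $Cs^{1/2}$. The last two bounds are at most $\eps/4$ by the choice of $s$ and $\delta$.

\smallskip
Fix a point $x$ as in Step 2. It remains to prove that $x\in J$. Whenever it is defined, write $I_{G_k}=I_k=(w_k^-,w_k^+)$ and $d_k=\dist(v,\partial I_k)$. Suppose that $d_k\ge\kappa$ with $\kappa\in\{\kappa_0,\kappa_1\}$. Since $B(x,r_{k+1})\subset3G_{k+1}$, we obtain from \eqref{eq:gap}, Corollary~\ref{cor:nondeg} and (b) that
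\begin{equation}\label{eq:next}
 \mu(B(x,r_{k+1}))\ge\theta(\kappa)r_{k+1}^{n-1},\qquad F_{k+1}(v)\ge\theta(\kappa)/\Lambda\ge c_*.
\end{equation}
In particular, $I_{k+1}$ is defined. If $G_{k+1}$ is not a cut, then
\begin{equation}\label{eq:nocut}
 w_{k+1}^-\le w_k^-+s_k,\qquad w_{k+1}^+\ge w_k^+-s_k.
\end{equation}

\smallskip
\textit{Step 3) Let $G_{i+1}$ and $G_{j+1}$, $i<j$, be consecutive cuts containing $x$. Suppose that $d_l\ge\kappa_1$ for $i<l\le j$. Then}
\begin{equation}\label{eq:drift}
 d_{j+1}\ge\min\{d_{i+1},d_j\}-Cs_i^{1/6}.
\end{equation}

\textit{Proof of Step 3).} Let $e$ be the selected endpoint of $G_{i+1}$, and let $t_1,t_2$ be its marked levels. By symmetry we may assume $e=w_{i+1}^-$. Since there is no cut in between, \eqref{eq:nocut} gives
\[
 w_j^-<e+Ls_i=t_1<t_2<v.
\]
Hence $t_1,t_2\in I_j$. Moreover, $5G_{j+1}\subset3G_{i+1}$, so (d) yields $F_{j+1}(t_1)+F_{j+1}(t_2)\le s_i^{3/2}$. By \eqref{eq:child}, we also have $F_{j+1}(w_j^+)\le2^{n-1}s_j^2$.

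Let $e'$ be any inner endpoint of $I_{j+1}$, and let $e''$ be the point between $e'$ and $v$ at distance $s_i$ from $e'$. Let $p$ be given by Step 1 for $G_{j+1}$. The preceding bounds and \eqref{eq:double} show that
\[
 |p|\le Cs_i^{3/2}\quad\text{at the five points }t_1,\ t_2,\ e',\ e'',\ w_j^+,
\]
whereas $p(v)\ge c_*/2$.

Put $\Delta=\dist(e',\{e,w_j^+\})\le2$, and suppose that $\Delta\ge6Ls_i$. The three sets $\{t_1,t_2\}$, $\{e',e''\}$ and $\{w_j^+\}$ then have mutual distances at least $\min\{\Delta/2,\kappa_1\}\ge\Delta/C$. The points within each pair are at least $s_i$ apart. Lemma~\ref{lem:interp} therefore gives
\[
 \frac{c_*}2\le C\|p\|\le C\frac{s_i^{3/2}}{s_i\Delta^3}.
\]
Thus $\Delta\le Cs_i^{1/6}$, and the same bound is trivial if $\Delta<6Ls_i$. Since $|e-v|\ge d_{i+1}$ and $|w_j^+-v|\ge d_j$, the distance $|e'-v|$ is at least the right-hand side of \eqref{eq:drift}. An endpoint of $I_{j+1}$ that is not inner has distance at least $d_j-s_j$ from $v$. This proves \eqref{eq:drift}.

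\smallskip
\textit{Step 4) One has $d_k\ge\kappa_1$ for all $k$.}

\textit{Proof of Step 4).} By (a) and \eqref{eq:dist}, we have $d_0\ge2\kappa_0$. Until the first cut occurs, \eqref{eq:next} and \eqref{eq:nocut} give inductively $d_k\ge2\kappa_0-Ls\ge\kappa_0$. If there is a first cut $G_{k_0}$, then \eqref{eq:next} with $\kappa=\kappa_0$ gives $F_{k_0}(v)\ge c_1$, and hence $d_{k_0}\ge2\kappa_1$.

For $j\ge k_0$, consider $\min_{k_0\le l\le j}d_l$. As long as this minimum is at least $\kappa_1$, the next interval is defined by \eqref{eq:next}. If $G_{j+1}$ is not a cut, the minimum decreases by at most $s_j$. If $G_{j+1}$ is a cut and $G_{i+1}$ is the preceding one, it decreases by at most $Cs_i^{1/6}$, by Step 3. Each $i$ is used at most once. The total decrease is therefore at most
\[
 Ls+C\sum_is_i^{1/6}\le Cs^{1/6}\le\kappa_1
\]
for small $s$, which closes the induction.

\smallskip
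Step 4 and \eqref{eq:next} give $\mu(B(x,r_k))\ge\theta(\kappa_1)r_k^{n-1}$ for all $k\ge1$. Hence $x\in J$.
\end{proof}

\section{Structure theory for the dissipation measure}\label{sec:structure}

Throughout this section $n\le4$, Assumption~\ref{ass} holds, and $u$ is an entropy solution in $\Omega$. We take $\gamma$ as in Lemma~\ref{lem:doubling} and set $\beta=\gamma/2$.

\subsection{Covering by adapted charts}\label{sec:cover}

By Theorem~\ref{thm:known}(ii), the restriction of $u$ to $\Omega\setminus J$ is continuous. Let $E\subset\Omega\setminus J$ be a compact set such that $V=u(E)$ consists of nondegenerate values. We fix constants in the following order.
\begin{itemize}
\item Choose $\lambda\le1/(4+4C_0)$ and $\eps_0$ as in Lemma~\ref{lem:small}(ii).
\item Choose $\delta\le\eps_0$ as in Proposition~\ref{prop:persist} with $\eps=\eps_0/4$.
\item Set $h_0=\delta/C_V$.
\end{itemize}
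For a small parameter $\ell>0$, let $h_k=\lambda^kh_0$ and $\ell_k=\lambda^k\ell$. For $x\in E$, define
\[
 \Phi_{x,k}(y)=x+\ell_kM(u(x),h_k)y,\qquad Q_{x,k}=\Phi_{x,k}(B_4).
\]
Let $U_{x,k}$ and $W_{x,k}$ be the corresponding solution and weight from Lemma~\ref{lem:chart}(iii). Then
\begin{equation}\label{eq:nested}
 \Phi_{x,k+1}(y)=\Phi_{x,k}(\lambda D_\lambda y),\qquad U_{x,k+1}(y)=\lambda^{-1}U_{x,k}(\lambda D_\lambda y).
\end{equation}

We call $(x,k)$ \emph{admissible} if $k\ge1$ and $|u-u(x)|\le h_j$ a.e.\ on $Q_{x,j}$ for all $j\le k$. In that case $U_{x,0},\dots,U_{x,k}$ are $\delta$-normalized. All the sets $Q_{x,k}$ lie in the $C\ell$-neighborhood $E_\ell$ of $E$. By compactness and Theorem~\ref{thm:known}(ii), if $\ell$ is small, then $(x,1)$ is admissible for every $x\in E$. The constants below are independent of $\ell$.

\begin{lemma}\label{lem:cover}
Let $S\subset E$, and let an admissible pair $(x,k(x))$ be given for each $x\in S$. There are countably many of these pairs, $(x_i,k_i)$, such that the sets $Q_{x_i,k_i}$ are disjoint and the outer $\mu$-measure of $S$ is at most $C\sum_iW_{x_i,k_i}$.
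\end{lemma}

\begin{proof}
For $k=1,2,\dots$ in turn, select a maximal family of sets $Q_{x,k}$ with $k(x)=k$ that are disjoint from each other and from those already selected. If $x'\in S$, then $Q_{x',k(x')}$ meets a selected set $Q_{x,k}$ with $k\le k(x')$. The intersection is open, so admissibility gives $|u(x')-u(x)|\le2h_k$. Lemma~\ref{lem:chart}(ii) and \eqref{eq:nested} imply
\[
 x'\in\Phi_{x,k}(B_{4+4C_0})\subset\Phi_{x,k-1}(B_1).
\]
By \eqref{eq:push} and Remark~\ref{rem:basic}(ii), the last set has $\mu$-measure at most $CW_{x,k-1}\le CW_{x,k}$.
\end{proof}

\begin{lemma}\label{lem:sum}
If the pairs $(x_i,k_i)$ are admissible and the sets $Q_{x_i,k_i}$ are disjoint, then
\[
 \sum_iW_{x_i,k_i}\,\calK(U_{x_i,k_i})\le C\ell^\gamma.
\]
\end{lemma}

\begin{proof}
Fix $k$ and partition $V$ into at most $C/h_k$ sets of diameter at most $h_k$. Consider one of them, $V'$. Choose $v'\in V'$, put $T=\ell_kM(v',h_k)$, and let
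\[
 \varphi(z)=|\det T|^{-1}\,|T^{-1}z|^{-n-\beta}\,\one_{\{|T^{-1}z|<4C_0\}}.
\]
Since $\|T\|\le C\ell_k$ and $\beta<\gamma$, we have $\int\varphi(z)|z|^\gamma\,dz\le C\ell_k^\gamma$.

If $k_i=k$ and $u(x_i)\in V'$, then $M(v',h_k)^{-1}M(u(x_i),h_k)$ and its inverse have norm at most $C_0$. A change of variables using \eqref{eq:push} therefore gives
\[
 W_{x_i,k}\,\calK(U_{x_i,k})\le Ch_k\int_{Q_{x_i,k}}\int\varphi(x-y)\,dm_{u(y)}(x)\,dy.
\]
By disjointness and Lemma~\ref{lem:doubling}, these terms sum to at most $Ch_k\ell_k^\gamma$. Summing over the sets $V'$ gives $C\ell_k^\gamma$, and summing over $k$ gives the claim.
\end{proof}

\subsection{Concentration and the chain rule}

\begin{theorem}[Concentration of the entropy dissipation]\label{thm:main}
Let $2\le n\le4$, let $A\in C^\infty(\R;\R^n)$ satisfy Assumption~\ref{ass}, and let $u\in L^\infty(\Omega)$ be an entropy solution of $\Div A(u)=0$. Then
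\[
 \mu(\Omega\setminus J)=0.
\]
In particular, this holds for \eqref{eq:cl} in space dimension $d\le3$ whenever $A(v)=(v,F(v))$ satisfies Assumption~\ref{ass}.
\end{theorem}

\begin{proof}
\textit{Step 1) Reduction to nondegenerate values.} Fix $v_0$ and let $S=\{x\in\Omega\setminus J:u(x)=v_0\}$. If $v\ne v_0$, then $m_v$ vanishes near every point of $S$, by continuity and Remark~\ref{rem:basic}(i). Hence $\mu(S)=0$. In view of Remark~\ref{rem:wronskian} and inner regularity, it suffices to prove $\mu(E)=0$ for a compact set $E$ as in Section~\ref{sec:cover}.

\smallskip
\textit{Step 2) Selection of dissipative charts.} Suppose that $(x,k)$ is admissible and $\mu^{U_{x,k}}(B_1)\le\eps_0$. Then $(x,k+1)$ is admissible by Lemma~\ref{lem:small}(ii) and \eqref{eq:nested}. Thus $E=S_\infty\cup S$, where all pairs $(x,k)$ with $x\in S_\infty$ and $k\ge1$ are admissible, and every $x\in S$ has an admissible pair $(x,k(x))$ with
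\begin{equation}\label{eq:dissipative}
 \mu^{U_{x,k(x)}}(B_1)>\eps_0.
\end{equation}
Apply Lemma~\ref{lem:cover} to $S_\infty$ with the same $k$ for every point. Since
\[
 W_{x,k}=\frac{h_k^2}{\ell_k}\,\frac{|Q_{x,k}|}{|B_4|},
\]
the outer measure of $S_\infty$ is at most $C\lambda^k\ell^{-1}|E_\ell|$. Letting $k\to\infty$ shows that $S_\infty$ is $\mu$-null. Applying the lemma to $S$, we obtain disjoint sets $Q_i$, with solutions $U_i$ satisfying \eqref{eq:dissipative} and weights $W_i$, such that
\[
 \mu(E)\le C\sum_iW_i.
\]

\smallskip
\textit{Step 3) Conclusion.} By Lemma~\ref{lem:sum}, the indices with $\calK(U_i)>\delta$ contribute at most $C\ell^\gamma/\delta$ to this sum. For every other index, Proposition~\ref{prop:persist} gives $\mu^{U_i}(B_1\setminus J^{U_i})\le\eps_0/2$. Together with \eqref{eq:dissipative} and \eqref{eq:push}, this yields $\mu(Q_i\cap J)\ge\eps_0W_i/2$. Consequently,
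\[
 \mu(E)\le C\ell^\gamma+C\mu(J\cap E_\ell).
\]
As $\ell\downarrow0$, the right-hand side tends to $C\mu(J\cap E)=0$.
\end{proof}

\begin{corollary}[Vol'pert's formula]\label{cor:chain}
Under the hypotheses of Theorem~\ref{thm:main}, for every $\eta\in C^2(\R)$ and every $q$ with $q'=\eta'a$,
\[
 \Div q(u)=\big(q(u^+)-q(u^-)\big)\cdot\nu\ \calH^{n-1}\llcorner J.
\]
In particular, $u$ conserves every entropy if and only if $\calH^{n-1}(J)=0$.
\end{corollary}

\begin{proof}
By \eqref{eq:entropy}, we have $|\Div q(u)|\le C\mu$. Theorem~\ref{thm:main} and Remark~\ref{rem:basic}(ii) show that $\Div q(u)=g\,\calH^{n-1}\llcorner J$ for some density $g$. Since $J$ is countably rectifiable, at $\calH^{n-1}$-a.e.\ $x\in J$ the blow-ups of this measure converge to $g(x)\calH^{n-1}\llcorner\nu(x)^\perp$. By Theorem~\ref{thm:known}(i), they also converge to the divergence of the field that equals $q(u^\pm(x))$ on the two half spaces. This identifies $g$. For the last assertion, note also that $\mu=0$ implies $J=\emptyset$.
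\end{proof}

\section{Splitting of shocks in high dimensions}\label{sec:split}

Proposition~\ref{prop:persist} rests on the fact that a polynomial of degree at most four has little room for double zeros. We now show what can happen when the degree is large. In this section $A=f_0$.

For $\rho>0$, let $O_\rho=\{z\in\mathbb C:\dist(z,[0,1])<\rho\}$. Let $\calQ$ be the set of real polynomials $g$ of degree at most $n-4$ that are positive on $[0,1]$, have no zeros in $O_{1/10}$, and satisfy $|g'/g|\le60$ there. We call a polynomial $p$ \emph{admissible on} $[v^-,v^+]$ if
\[
 p\big(v^-+(v^+-v^-)z\big)=z^2(1-z)^2g(z)\qquad\text{for some }g\in\calQ.
\]

\begin{lemma}\label{lem:split}
There is $n_0$ such that the following holds for $n\ge n_0$. Let $p$ be admissible on $[v^-,v^+]$, and let $v_1,v_2$ be the trisection points of this interval. Then $p=p_1+p_2$, where $p_i$ is admissible on both $[v^-,v_i]$ and $[v_i,v^+]$.
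\end{lemma}

\begin{proof}
We may assume that the interval is $[0,1]$ and that $g(0)=1$. The polynomial $H(z)=(z-\frac13)^2+(z-\frac23)^2$ has its zeros at $\frac12\pm\frac{\sqrt{-1}}6$, so $|H'/H|\le20$ on $O_{1/15}$. The functions $g/H$ form a normal family on $O_{1/10}$ and are bounded away from zero, independently of $n$. By Runge's theorem and compactness, for large $n$ there is a real polynomial $P$ of degree at most $n-6$ that approximates $g/H$ on $\overline{O_{1/12}}$ within any prescribed error. The threshold for $n$ is independent of $g$.

The remainder $R=g-HP$ is small on $\overline{O_{1/12}}$. Let $R_1$ be the first-order Taylor polynomial of $R/(z-\frac13)^2$ at $\frac23$. Then
\[
 R=(z-\tfrac13)^2R_1+(z-\tfrac23)^2R_2
\]
with a polynomial $R_2$ of degree at most $n-6$. Both $R_1$ and $R_2$ are small on $\overline{O_{1/12}}$, by Cauchy's estimates and the maximum principle. If the error is small enough, $P_i=P+R_i$ is positive on $[0,1]$, has no zeros in $O_{1/15}$, and satisfies $|P_i'/P_i|\le81$ there.

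Set $p_i=z^2(1-z)^2(z-v_i)^2P_i$, so that $p=p_1+p_2$. Let $T$ be the increasing affine map from $[0,1]$ onto $[0,v_i]$ or $[v_i,1]$, and let $e\in\{0,1\}$ be the endpoint outside its image. Then $p_i(Tz)$ is a positive multiple of $z^2(1-z)^2\tilde g(z)$, where $\tilde g(z)=(Tz-e)^2P_i(Tz)$. For $z\in O_{1/10}$ we have $Tz\in O_{1/15}$ and $|Tz-e|\ge4/15$. Hence $|\tilde g'/\tilde g|\le\frac23(8+81)<60$, and $\tilde g\in\calQ$.
\end{proof}

\begin{theorem}\label{thm:example}
Let $n\ge n_0$. There is $c>0$ such that for every $\eps>0$ there are a function $u:B_1\to[0,1]$ and a compact set $K\subset B_1$ with the following properties.
\begin{enumerate}
\item The distributions $m_v$, $v\in[0,1]$, defined by \eqref{eq:mv} are signed measures of uniformly bounded total variation, and $|\Div A(u)|(B_1)\le\eps$.
\item The function $u$ is continuous at every point of $K$.
\item The measure $\mu=\int_0^1m_v\,dv$ satisfies $\mu(K)\ge c$ and $|\mu|(B_1\setminus K)\le\eps$.
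\end{enumerate}
\end{theorem}

The chain rule for the entropy $u^2/2$ would give $\mu=-u\Div A(u)$ on $K$. It therefore fails as soon as $\eps<c$.

\begin{proof}
Consider a flat face across which a piecewise constant function jumps between $v^-<v^+$. Let $\nu$ be the unit normal pointing to the side $v^-$. For $w\in[v^-,v^+]$, the density of $m_w$ on the face is
\[
 p(w)=\nu\cdot\big(A(v^+)-A(w)\big).
\]
The map $\nu\mapsto p$ is a linear bijection from $\R^n$ onto the polynomials of degree at most $n$ that vanish at $v^+$. If $p$ is admissible on $[v^-,v^+]$, then the density is nonnegative on this interval and zero outside it.

We construct piecewise constant functions $u_k$, each with finitely many \emph{active} faces. These are compact polytopes with admissible polynomials and with $v^+-v^-\le(2/3)^k$. They have disjoint compact neighborhoods in $B_1$, on each of which $u_k$ is a single planar jump. The rest of the jump set is called \emph{passive}. We start from the planar jump $u_0$ through the origin whose polynomial is a positive multiple of $w^2(1-w)^2$. Its active face is a polytope filling almost all of the jump set.

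\smallskip
\textit{Step 1) Splitting an active face.} Write $p=p_1+p_2$ as in Lemma~\ref{lem:split}, and let $\nu=\nu_1+\nu_2$ be the corresponding decomposition. The vectors $\nu_1,\nu_2$ are linearly independent, since $p_1$ and $p_2$ have different zeros. In their span, take a triangle whose outer normals, weighted by the side lengths, are $-t\nu$, $t\nu_1$ and $t\nu_2$.

Fill almost all of the face with the bases of parallel prisms having this cross-section, placed on the side $v^-$. Assign the value $v^+$ to these prisms. As $t\downarrow0$, their ends have arbitrarily small total area. Their other exposed faces have normals $\nu_i/|\nu_i|$, with total area $|\nu_i|$ times the area covered.

On almost all of each face with normal $\nu_i/|\nu_i|$, erect a very thin right prism on the side $v^-$ and assign it the value $v_i$. Its lateral area is arbitrarily small. Since $p_i(v_i)=0$, its base and top are jumps over $[v_i,v^+]$ and $[v^-,v_i]$, both with polynomial $p_i/|\nu_i|$. After shrinking them slightly, we take them as the new active faces.

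All changes take place in the interior of the neighborhood of the old face and use values in $[v^-,v^+]$. We choose the new neighborhoods in that interior as well. Since $p=p_1+p_2$, we can arrange that for every $w$ the mass of $m_w$ on the new active faces lies between $1-2^{-k-2}$ and $1$ times its mass on the old face. We can also arrange that $\|u_{k+1}-u_k\|_1\le2^{-k}$, and that the passive area stays below a prescribed $\eps'>0$ for all $k$.

\smallskip
\textit{Step 2) Passage to the limit.} Let $u=\lim_ku_k$, and let $K$ be the intersection over $k$ of the unions of the neighborhoods. Each point of $K$ is interior to a neighborhood of every generation $k$, on which $u$ oscillates by at most $(2/3)^k$. This proves (ii).

For each $w$, the measure $m_w^{u_k}$ is the sum of a nonnegative active part of uniformly bounded mass and a passive part of total variation at most $C\eps'$. The active part vanishes for $w=0$, and $m_0^{u_k}=-\Div A(u_k)$. Since $m_w^{u_k}\to m_w^u$ in distributions, (i) follows for small $\eps'$.

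After integration in $w$, the active parts have mass at least a constant $2c>0$ depending only on $n$. Each of their weak limits is carried by $K$. Thus $\mu$ differs by at most $C\eps'$ in total variation from a nonnegative measure on $K$ of mass at least $2c$. This proves (iii).
\end{proof}

\end{document}
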